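\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\dbl}[1]{\langle #1\rangle}

\title{The Strong Colouring Conjecture for Large Maximum Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study decompositions of vertex-partitioned graphs into independent transversals. By a theorem of Haxell, a graph of maximum degree $\Delta$ whose vertices are partitioned into classes of size $2\Delta$ has an independent transversal. The Strong Colouring Conjecture asserts that its whole vertex set splits into $2\Delta$ independent transversals. We prove this conjecture for every sufficiently large $\Delta$, with no restriction on the number of vertices. The bound $2\Delta$ is best possible. The proof has two parts. Using invariants of $\mathrm{SL}_2$ in characteristic $p$, we show that a graph of maximum degree slightly above $p/2$ is strongly $(p-1)$-colourable unless it has a complete bipartite subgraph on $p$ vertices. A homological argument then reduces the class size from $2\Delta$ to $p-1$ while destroying all such subgraphs.
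\end{abstract}

\maketitle

\section{Introduction}

Consider a graph $G$ and a partition $\mathcal V=(V_1,\dots,V_m)$ of $V(G)$. An \emph{independent transversal} (IT) of $(G,\mathcal V)$ is an independent set that meets every class in exactly one vertex. We call $G$ \emph{strongly $k$-colourable} if, after adding fewer than $k$ isolated vertices to make $|V(G)|$ divisible by $k$, every partition into classes of size $k$ has $k$ pairwise disjoint ITs. These ITs form a proper colouring in which each class receives each colour once. The \emph{strong chromatic number} $s\chi(G)$ is the least such $k$. It was introduced by Alon~\cite{Alon88} and Fellows~\cite{Fellows}, and Fellows showed that $G$ is strongly $k$-colourable for every $k\ge s\chi(G)$.

The class size that forces a single IT was determined by Haxell~\cite{Hax95,Hax01}.

\begin{theorem}\label{thm:haxell}
If $G$ has maximum degree at most $\Delta$, where $\Delta\ge1$, and every class of $\mathcal V$ has size at least $2\Delta$, then $(G,\mathcal V)$ has an IT.
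\end{theorem}

Szab\'o and Tardos~\cite{ST} showed that $2\Delta-1$ does not suffice for any $\Delta$. Much recent work concerns the family of all ITs at or just above this threshold. For classes of size $2\Delta+1$, Buys, Kang and Ozeki~\cite{BKO} proved that any two ITs are linked by single-vertex changes. Hajebi and Haxell~\cite{HH}, building on~\cite{GH}, found such a sequence in polynomial time for fixed $\Delta$. For classes of size $2\Delta$, Cames van Batenburg, Haxell, Kang and Wdowinski~\cite{CHKW} proved that there are exponentially many ITs. A much older question is whether, at the same threshold, this family contains a partition of the vertex set. The following folklore statement, first made explicit by Aharoni, Berger and Ziv~\cite{ABZ}, is the Strong Colouring Conjecture.

\begin{conjecture}\label{conj}
Every graph $G$ of maximum degree $\Delta\ge1$ satisfies $s\chi(G)\le2\Delta$.
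\end{conjecture}

Alon~\cite{Alon92} proved that $s\chi(G)=O(\Delta)$. Haxell obtained the bounds $3\Delta-1$ in~\cite{Hax04} and $(11/4+o(1))\Delta$ in~\cite{Hax08}. The fractional version of the conjecture was proved in~\cite{ABZ}. For graphs on $n$ vertices, the conjecture holds when $\Delta\ge n/6$ (Axenovich and Martin~\cite{AM}), and it holds asymptotically when $\Delta$ is linear in $n$ (Lo and Sanhueza-Matamala~\cite{LS}). For partitions in which no vertex has many neighbours in a single class, see Loh and Sudakov~\cite{LohS} and Zhang~\cite{Zhang}.

We prove the conjecture for all but finitely many values of $\Delta$.

\begin{theorem}\label{thm:main}
There is a constant $\Delta_0$ such that, for every $\Delta\ge\Delta_0$, every graph $G$ of maximum degree at most $\Delta$ satisfies $s\chi(G)\le2\Delta$.
\end{theorem}

So for large $\Delta$, the class size that forces one IT is exactly the class size that forces a decomposition into ITs.

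The proof combines two results. A \emph{biclique} is a complete bipartite subgraph with two nonempty sides, not necessarily induced. The first result says that, when the number of colours is one less than a prime, the degree may exceed the conjectured limit as long as there is no large biclique.

\begin{theorem}\label{thm:prime}
Let $p$ be a sufficiently large prime. If $G$ has maximum degree at most $p/2+p^{0.6}$ and has no biclique with $p$ vertices, then $G$ is strongly $(p-1)$-colourable.
\end{theorem}

The second result lets us descend from $2\Delta$ colours to $p-1$ colours.

\begin{theorem}\label{thm:remove}
Let $\Delta$ be sufficiently large, let $k=2\Delta$, and let $r$ be an integer with $1\le r\le k^{0.53}$. Suppose that $G$ has maximum degree at most $\Delta$ and that all classes of $\mathcal V$ have size $k$. Then $(G,\mathcal V)$ has $r$ disjoint ITs whose deletion leaves no biclique with more than $k-r$ vertices.
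\end{theorem}

To prove Theorem~\ref{thm:prime}, we call a graph \emph{live} if its graph polynomial divides a suitable $\mathrm{SL}_2$-invariant in characteristic $p$. Live graphs are strongly $(p-1)$-colourable. The main algebraic fact is that, in a live graph of maximum degree at most $0.6p$, each vertex lies in at most one non-edge whose addition destroys liveness. From this we deduce, by combinatorial arguments, that a minimal graph that is not live must be a biclique. For Theorem~\ref{thm:remove}, we build the requirement of meeting large bicliques into a simplicial complex of partial $r$-colourings, and apply the topological Hall theorem of Aharoni and Haxell~\cite{AH} and Meshulam~\cite{Mes01}.

The use of the graph polynomial follows Alon and Tarsi~\cite{AT}, and Fleischner and Stiebitz~\cite{FS} applied it to the strong colouring of cycles. The representation theory we need is that underlying the Verlinde category of Gelfand and Kazhdan~\cite{GK} and Georgiev and Mathieu~\cite{GM}. The number $p-1$ plays a similar role in Glynn's work on Latin squares~\cite{Glynn} and in the coloured Tverberg theorem of Blagojevi\'c, Matschke and Ziegler~\cite{BMZ}. A link between bicliques and the strong chromatic number was proposed by Markstr\"om~\cite{Mar}.

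Section~\ref{sec:prelim} collects the known results that we use. In Section~\ref{sec:live} we define live graphs and prove their basic properties. Section~\ref{sec:dead} contains the proof of Theorem~\ref{thm:prime}. In Section~\ref{sec:remove} we prove Theorem~\ref{thm:remove} and deduce Theorem~\ref{thm:main}. Section~\ref{sec:open} lists some open problems.

\section{Definitions and Preliminary Results}\label{sec:prelim}

All graphs are finite and simple, and $[n]=\{1,\dots,n\}$. We write $d(v)$, $N(v)$ and $N[v]$ for the degree, neighbourhood and closed neighbourhood of $v$. Two vertices are \emph{twins} if the transposition exchanging them is an automorphism. We use the Chernoff bound and the symmetric Lov\'asz Local Lemma in their usual forms~\cite{AS}. We also need the following theorem of Baker, Harman and Pintz~\cite{BHP}.

\begin{theorem}\label{thm:bhp}
For all sufficiently large $x$, there is a prime in $[x-x^{0.525},x]$.
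\end{theorem}

\subsection{Simplicial complexes}
For a complex $\mathcal K$, let $\eta(\mathcal K)$ be the least $i\ge0$ with $\widetilde H_{i-1}(\mathcal K;\mathbb Q)\ne0$, or $\infty$ if there is none. Thus $\eta(\{\emptyset\})=0$ and cones have $\eta=\infty$. The complex of independent sets of a matroid has $\eta$ at least its rank~\cite{Bj}. We write $\mathcal K[W]$ for the set of faces contained in $W$. The next statement is the topological Hall theorem~\cite{AH,Mes01}; see also~\cite[Proposition 5.1]{ABM}.

\begin{theorem}\label{thm:hall}
Let $W_1,\dots,W_n$ partition the ground set of $\mathcal K$. If $\eta(\mathcal K[\bigcup_{i\in I}W_i])\ge|I|$ for every nonempty $I\subseteq[n]$, then some face of $\mathcal K$ meets each $W_i$ exactly once.
\end{theorem}

For a graph $\Gamma$ and $W\subseteq V(\Gamma)$, let $\mathcal I(W)$ be the complex of independent subsets of $W$, and put $\eta(W)=\eta(\mathcal I(W))$. We use two standard estimates (compare~\cite{Mes03}).

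\begin{lemma}\label{lem:filter}\leavevmode
\begin{enumerate}[(a)]
\item For every complex $\mathcal K$ and set $Y$,
\[\eta(\mathcal K)\ge\min\{|F|+\eta(\operatorname{lk}_{\mathcal K}(F)[Y]):F\in\mathcal K,\ F\cap Y=\emptyset\}.\]
\item Let $x\in W$, and let $y_1,\dots,y_d$ be its neighbours in $W$, in any order. Then
\[\eta(W)\ge1+\min_{i\in[d]}\eta\bigl(W\setminus(\{y_1,\dots,y_{i-1}\}\cup N[y_i])\bigr),\]
where an empty minimum is $\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), filter the augmented chain complex by the number of elements outside $Y$. The quotients are direct sums of the chain complexes of $\operatorname{lk}_{\mathcal K}(F)[Y]$, shifted by $|F|$. For (b), part (a) gives $\eta(W)\ge\min\{\eta(W\setminus\{y\}),1+\eta(W\setminus N[y])\}$. Apply this to $y_1,\dots,y_d$ in turn. Once they are all deleted, the complex is a cone with apex $x$.
\end{proof}

\subsection{Representations of $\mathrm{SL}_2$}
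Let $\mathbb F$ be an algebraically closed field of odd characteristic $p$. Let $S_d$ be the $\mathrm{SL}_2(\mathbb F)$-module of binary forms of degree $d$. A \emph{tilting module} is a direct summand of a finite direct sum of tensor powers of $S_1$. It is \emph{negligible} if all its indecomposable summands have dimension divisible by $p$. The following facts are standard; see~\cite[II.2, II.4 and II.E]{Jantzen} and~\cite{GM}.

\begin{enumerate}[(T1)]
\item The indecomposable tilting modules that are not negligible are $S_0,\dots,S_{p-2}$. The tensor product of a negligible module and a tilting module is negligible.
\item $S_{p-2}\otimes S_{p-2}$ is the direct sum of $S_0$ and a negligible module, and its space of invariants is one-dimensional.
\item If $a\le p-2<b$, then every homomorphism $S_a\to S_b$ is zero.
\item The rational cohomology group $H^1(\mathrm{SL}_2,T)$ vanishes for every tilting module $T$. Hence a surjection whose kernel is tilting is surjective on invariants.
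\end{enumerate}

If an invariant linear functional is nonzero on an invariant vector, then that vector spans a trivial summand. So \emph{in a negligible module, every invariant functional vanishes on every invariant vector}.

\section{Proofs: Live Graphs}\label{sec:live}

In this section and the next, $p$ is a sufficiently large prime. Give each vertex $v$ two variables $x_v,y_v$. Put $[uv]=x_uy_v-x_vy_u$, and for a graph $F$ put $P_F=\prod_{uv\in E(F)}[uv]$. This invariant is defined up to sign. For a finite set $\Omega$, we identify $S_{p-2}^{\otimes\Omega}$ with the space of polynomials that are homogeneous of degree $p-2$ in $(x_v,y_v)$ for each $v\in\Omega$.

\begin{definition}
A graph $F$ is \emph{live} if there are a finite set $\Omega\supseteq V(F)$, an invariant $P\in S_{p-2}^{\otimes\Omega}$ divisible by $P_F$, and an invariant functional $\varphi$ with $\varphi(P)\ne0$. Otherwise $F$ is \emph{dead}. Two nonadjacent vertices $u,v$ of a live graph $F$ are \emph{tied} if $F+uv$ is dead.
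\end{definition}

The action of $-I\in\mathrm{SL}_2$ shows that $|\Omega|$ is even. By (T2), we may always add two new elements $a,b$ to $\Omega$ and multiply $P$ by $[ab]^{p-2}$. Hence edgeless graphs are live, and liveness is preserved under isomorphisms, taking subgraphs and adding isolated vertices. Tied vertices remain tied in every live supergraph.

\begin{lemma}\label{lem:colour}
Every live graph is strongly $(p-1)$-colourable.
\end{lemma}

\begin{proof}
Let $\Omega,P,\varphi$ witness that $F$ is live, and let $V(F)$ be partitioned into classes of size $p-1$. After enlarging $\Omega$, we can extend this to a partition of $\Omega$ into classes of size $p-1$. Fix pairwise linearly independent points $\alpha_1,\dots,\alpha_{p-1}\in\mathbb F^2$. Evaluation at these points is a basis of $S_{p-2}^*$. Order each class, and define
\[\delta(Q)=\sum_c\operatorname{sgn}(c)\,Q\bigl((\alpha_{c(v)})_{v\in\Omega}\bigr).\]
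Here $c$ ranges over the maps $\Omega\to[p-1]$ that are bijective on each class, and $\operatorname{sgn}(c)$ is the product of the signs of these bijections.

The functional $\delta$ is a tensor product of determinants of $S_{p-2}$, so it is invariant. Since $(p-1)!\ne0$, it is nonzero on the product of the alternating tensors of the classes, which is an invariant vector. By (T1) and (T2), $S_{p-2}^{\otimes\Omega}$ is the direct sum of $S_0$ and a negligible module. So, on invariant vectors, both $\delta$ and $\varphi$ are nonzero multiples of the projection to $S_0$. Therefore
\begin{equation}\label{eq:det}
\delta(P)\ne0.
\end{equation}
Some term of $\delta(P)$ is nonzero. As $P_F$ divides $P$, the corresponding $c$ is a proper colouring of $F$.
\end{proof}

The next lemma contains all the remaining algebra in the paper.

\begin{lemma}\label{lem:ties}
Let $u$ and $v$ be tied in a live graph $F$.
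\begin{enumerate}[(a)]
\item We have $d(u)+d(v)\ge p-2$.
\item If $u$ is also tied to $w\ne v$, and $u,v,w$ have degree at most $p-3$, then $d(u)+d(v)+d(w)\ge2p-4$.
\item The vertices $u$ and $v$ are not twins.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega,P,\varphi$ witness that $F$ is live, and write $P=P_FQ$. Then $Q$ is an invariant of degree $a_z=p-2-d(z)$ at each $z\in\Omega$, where $d(z)=0$ for $z\notin V(F)$.

Suppose that (b) fails. Then $a_u,a_v,a_w\ge1$ and $a:=a_u+a_v+a_w\ge p-1$. Put $N=S_{a_u}\otimes S_{a_v}\otimes S_{a_w}$, so that $Q\in N\otimes T$ for a tilting module $T$. Let
\[N_v=S_{a_u-1}\otimes S_{a_v-1}\otimes S_{a_w},\qquad N_w=S_{a_u-1}\otimes S_{a_v}\otimes S_{a_w-1},\]
and $N_{vw}=S_{a_u-2}\otimes S_{a_v-1}\otimes S_{a_w-1}$, where $S_{-1}=0$. Consider the complex
\[0\longrightarrow N_{vw}\longrightarrow N_v\oplus N_w\longrightarrow N\longrightarrow S_a\longrightarrow0.\]
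Its maps are $f\mapsto([uw]f,-[uv]f)$, then $(g,h)\mapsto[uv]g+[uw]h$, and then the identification of the three pairs of variables. It is exact at the first two terms because $[uv]$ and $[uw]$ are coprime. The last map is onto. Exactness at $N$ follows from
$\dim N-\dim N_v-\dim N_w+\dim N_{vw}=a+1$.

By (T1), $N=N'\oplus N''$, where $N'$ is a sum of modules $S_i$ with $i\le p-2$ and $N''$ is negligible. Split $Q=Q'+Q''$ accordingly; both parts are invariant. As $N''\otimes T$ is negligible, $\varphi(P_FQ'')=0$, and so $\varphi(P_FQ')\ne0$. By (T3), $N'$ lies in the kernel of $N\to S_a$. Since $N_{vw}\otimes T$ is tilting, (T4) gives invariants $Q_v,Q_w$ with
\[Q'=[uv]Q_v+[uw]Q_w.\]
One of $\varphi(P_F[uv]Q_v)$ and $\varphi(P_F[uw]Q_w)$ is nonzero. Thus $F+uv$ or $F+uw$ is live, a contradiction.

If (a) fails, then $a_u,a_v\ge1$ and $a_u+a_v\ge p-1$. The same argument applies to the exact sequence
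$0\to S_{a_u-1}\otimes S_{a_v-1}\to S_{a_u}\otimes S_{a_v}\to S_{a_u+a_v}\to0$,
and shows that $F+uv$ is live.

Finally, suppose that $u$ and $v$ are twins, and let $P'$ be obtained from $P$ by exchanging them. The invariant $P-P'$ is divisible by $P_F$ and by $[uv]$, and hence by their product. Define $\delta$ using a partition in which $u$ and $v$ share a class. By \eqref{eq:det}, $\delta(P-P')=2\delta(P)\ne0$. So $F+uv$ is live, a contradiction.
\end{proof}

\begin{definition}
A graph is \emph{tame} if it is live and has maximum degree at most $0.6p$. A set $A$ of at most $0.6p$ vertices of a tame graph is \emph{saturated} if adding a new vertex with neighbourhood $A$ gives a dead graph.
\end{definition}

By Lemma~\ref{lem:ties}(b), \emph{in a tame graph each vertex is tied to at most one other vertex}. The same is true in live graphs of maximum degree at most $0.6p+1$. A saturated set is nonempty, and it remains saturated in every tame supergraph. Minimal saturated sets are minimal under inclusion.

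\begin{lemma}\label{lem:sat}
Let $F$ be tame.
\begin{enumerate}[(a)]
\item Let $A$ be a minimal saturated set and let $v\in A$. Adding a new vertex $y$ with neighbourhood $A\setminus\{v\}$ gives a live graph in which $y$ is tied to $v$. Moreover, $|A|+d(v)\ge p-1$.
\item No vertex of a minimal saturated set $A$ is tied in $F$ or has a twin outside $A$.
\item If $u$ is tied to some vertex, then $N(u)$ is saturated.
\item Let $A,A'$ be saturated and let $t\ge5$. Suppose that $|A|$, $|A'|$ and the maximum degree of $F$ are at most $p/2+t$. If $|A\cap A'|\ge5t$, then $A\cap A'$ is saturated.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from minimality and Lemma~\ref{lem:ties}(a). For (b), let $v\in A$ and add $y$ as in (a). If $v$ were tied in $F$, it would now be tied to two vertices. If $v$ had a twin $v'\notin A$, then $y$ would be tied to both $v$ and $v'$. For (c), let $u$ be tied to $v$, and add a vertex $u'$ with neighbourhood $N(u)$. If the result were live, then $v$ would be tied to both $u$ and $u'$.

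Suppose that (d) fails, and add a vertex $y$ with neighbourhood $A\cap A'$. Add edges from $y$ to $A\cup A'$ for as long as this can be done with the graph remaining live. At the end, $y$ is tied to a vertex of $A\setminus A'$ and to a vertex of $A'\setminus A$. We have $d(y)\le p-3t$, so these three degrees sum to at most $2p-t$. This contradicts Lemma~\ref{lem:ties}(b).
\end{proof}

Our last lemma on live graphs shows that saturated sets with small pairwise intersections cannot all be heavily covered by one another.

\begin{lemma}\label{lem:overlap}
Let $F$ be live with maximum degree at most $0.51p$, and let $1\le t\le p/100$ and $1\le L\le\sqrt p$. Let $\mathcal A$ be a nonempty family of saturated sets such that:
\begin{enumerate}[(i)]
\item each member has size at most $p/2+t$ and contains at least $p/5$ vertices of degree at most $p/2+t$;
\item any two members share at most $p/100$ vertices;
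\item each vertex lies in at most $L$ members.
\end{enumerate}
Then some member has at most $510tL^2$ vertices that lie in other members.
\end{lemma}

\begin{proof}
We enlarge $F$ step by step, maintaining a minimal saturated subset $A^*\subseteq A$ for each $A\in\mathcal A$. To \emph{use} $B\in\mathcal A$ at $z\in B^*$, add a new vertex with neighbourhood $B^*\setminus\{z\}$, and then shrink every $A^*$ to a minimal saturated set. By Lemma~\ref{lem:sat}(a),(b), the graph stays live and $z$ now lies in no $A^*$. A member that has been used $\lceil p/(20L)\rceil$ times is \emph{exhausted} and is not used again. Thus all degrees stay below $0.57p$.

Let $\lambda(A)$ be the number of added edges with an end in $A$, divided by $p$. By Lemma~\ref{lem:sat}(a), $|A^*|\ge0.43p-1$. So $A^*$ contains at least $p/10$ of the vertices described in (i), and one of these has current degree at most $p/2+t+10\lambda(A)$. Applying Lemma~\ref{lem:sat}(a) to this vertex gives
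\begin{equation}\label{eq:shrink}
|A\setminus A^*|\le3t+10\lambda(A).
\end{equation}

To \emph{process} $A$, repeat the following while possible: choose a member $B\ne A$ that is not exhausted and a vertex $z\in A^*\cap B^*$, and use $B$ at $z$. Each use removes a vertex from $A^*$, and by (ii) it raises $\lambda(A)$ by at most $1/100$. If $\lambda(A)\le t$ at the start, then by \eqref{eq:shrink} the number $g$ of uses satisfies $g\le13t+g/10$. Hence $g\le15t$.

Each use raises $\sum_A\lambda(A)$ by at most $L$. So after $i$ members have been processed in this way, at most $15Li$ members have $\lambda(A)>t$. We can therefore process $n=\lceil|\mathcal A|/(20L)\rceil$ distinct members, each having $\lambda(A)\le t$ when its turn begins. At the end, \eqref{eq:shrink} gives
\[\sum_{A\in\mathcal A}|A\setminus A^*|\le3t|\mathcal A|+150tLn\le210tLn.\]
There were at most $15tn$ uses, so the exhausted members cover at most $300tLn$ vertices.

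Let $z$ lie in a processed member $A$ and in another member $B$. Then $z\notin A^*$, or $z\notin B^*$, or $B$ is exhausted. So there are at most $510tLn$ such vertices $z$. Each lies in at most $L$ processed members, and averaging over these $n$ members proves the lemma.
\end{proof}

\section{Proofs: Minimal Dead Graphs}\label{sec:dead}

Put $j=\lceil p^{0.6}\rceil$. Throughout this section, $H$ is a dead graph of maximum degree at most $p/2+j$ all of whose proper subgraphs are live. We show that $H$ has a biclique with $p$ vertices.

The graph $H$ has no isolated vertices. For each edge $uv$, the vertices $u,v$ are tied in $H-uv$, so $d_H(u)+d_H(v)\ge p$ by Lemma~\ref{lem:ties}(a). Hence every degree of $H$ lies in $[p/2-j,\,p/2+j]$.

\begin{lemma}\label{lem:triangles}
Adjacent vertices of $H$ have fewer than $5j$ common neighbours.
\end{lemma}

\begin{proof}
Suppose that this fails for an edge $uv$, and work in $H-uv$. By Lemma~\ref{lem:sat}(c),(d), the set $N(u)\cap N(v)$ is saturated, so it has at least $p/2-j-1$ vertices. We can therefore make $u$ and $v$ nonadjacent twins by adding at most $4j$ edges at $u$ and $v$. Each addition keeps the graph tame, since $u$ and $v$ are tied only to each other. This contradicts Lemma~\ref{lem:ties}(c).
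\end{proof}

For a graph $F$ and $P\subseteq V(F)$, let $F\dbl P$ be the blow-up in which each $z\in P$ is replaced by two nonadjacent twins, namely $z$ and a \emph{copy} of $z$. If $w\notin P$ and $F\dbl P$ is tame, then $F\dbl{P\cup\{w\}}$ is dead exactly when the neighbourhood of $w$ in $F\dbl P$ is saturated. The next lemma says that if a vertex cannot be doubled, then only a few of its neighbours can be doubled together.

\begin{lemma}\label{lem:double}
Let $H_0$ be obtained from $H$ by deleting an edge, and take all neighbourhoods in $H_0$. Let $t$ be an integer with $j\le t\le p^{0.8}$. Suppose that $H_0\dbl P$ is live with maximum degree at most $0.55p$, and that $H_0\dbl{P\cup\{w\}}$ is dead. Suppose also that $w$, and at least half of the neighbours of $w$, have at most $t$ neighbours in $P$ each. Then $H_0\dbl{P\cup Q}$ is dead for every $Q\subseteq N(w)\setminus P$ with $|Q|\ge5t$.
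\end{lemma}

\begin{proof}
We may assume that $|Q|=5t$. Suppose that $H_0\dbl{P\cup Q}$ is live, and hence tame. The neighbourhood of $w$ in $H_0\dbl P$ has size at most $p/2+2t$ and is still saturated in $H_0\dbl{P\cup Q}$. Let $A$ be a minimal saturated subset of it. By Lemma~\ref{lem:sat}(b), $A$ avoids $Q$, so $|A|\le p/2-3t$.

On the other hand, $|A|\ge0.4p-1$. So $A$ contains at least $p/10$ vertices of $N(w)$ that have at most $t$ neighbours in $P$. By Lemma~\ref{lem:triangles}, each vertex of $Q$ has fewer than $5j$ neighbours in $N(w)$. Hence one of these $p/10$ vertices has at most $250tj/p<t-1$ neighbours in $Q$. Its degree in $H_0\dbl{P\cup Q}$ is less than $p/2+3t-1$, contradicting Lemma~\ref{lem:sat}(a).
\end{proof}

We now find a biclique of moderate size. This is the only step of the section that is not local.

\begin{lemma}\label{lem:small}
The graph $H$ contains $K_{40j,40j}$.
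\end{lemma}

\begin{proof}
Suppose not. Put $J=\lceil p^{0.7}\rceil$ and $q=p^{0.8}$. Choose each vertex independently with probability $4q/p$. By the Chernoff bound and the Local Lemma, there is a set $\Phi$ in which every vertex of $H$ has between $q+1$ and $3q$ neighbours. Fix $u\in\Phi$ and an edge $uv$. Put $H_0=H-uv$, and let $N(\cdot)$ refer to $H_0$.

\smallskip\noindent\textbf{Step 1: Many saturated sets.}
For $P\subseteq\Phi$ with $H_0\dbl P$ live, let
\[X(P)=\{w\in\Phi\setminus P:H_0\dbl{P\cup\{w\}}\text{ is dead}\}.\]
Choose $P$ to maximize $|X(P)|-q|P|/(20J)$, and put $X=X(P)$. By Lemma~\ref{lem:sat}(c), $u\in X(\emptyset)$. Therefore
\begin{equation}\label{eq:P}
|P|<20J|X|/q.
\end{equation}

Start from $H_0\dbl P$. For each $w\in X$, let $A_w$ be a minimal saturated subset of the neighbourhood of $w$ in this graph. While some $A_w$ contains a vertex $z$ that lies in $P$ or is a copy, do the following: add a new vertex with neighbourhood $A_w\setminus\{z\}$, discard the index $w$, and shrink the remaining sets to minimal saturated sets. By Lemma~\ref{lem:sat}(a),(b), the graph stays live and no $z$ occurs twice. So there are at most $2|P|$ steps.

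Let $F$ be the final graph and $X'$ the set of remaining indices. Then $|X'|\ge2|X|/3$, and $A_w\subseteq N(w)\setminus P$ for all $w\in X'$. The copies and the added vertices correspond to distinct elements of $\Phi$, so all degrees stay at most $p/2+4q$ throughout. For $z\in V(H)$, put $\ell(z)=d_F(z)-d_{H_0}(z)$. Then
\begin{equation}\label{eq:load}
\ell(z)\ge|N(z)\cap P|\qquad\text{and}\qquad\sum_z\ell(z)\le3p|P|.
\end{equation}
By Lemma~\ref{lem:sat}(a), $|N(w)\setminus A_w|\le5q$ for every $w\in X'$.

\smallskip\noindent\textbf{Step 2: The sets meet a small common set.}
Call $w\in X'$ \emph{light} if at least half of its neighbours $z$ have $\ell(z)\le J$. Let $w$ be light. Then $A_w$ contains at least $p/5$ vertices of degree at most $p/2+j+J$ in $F$. So Lemma~\ref{lem:sat}(a) gives $|N(w)\setminus A_w|\le2J$, and in particular $|N(w)\cap P|\le2J$.

Let $Q\subseteq(N(w)\cap\Phi)\setminus P$ be maximal with $H_0\dbl{P\cup Q}$ live. Lemma~\ref{lem:double}, with $t=2J$, gives $|Q|<10J$. The set $X(P\cup Q)$ contains both $X$ and $(N(w)\cap\Phi)\setminus(P\cup Q)$. By the choice of $P$, it has at most $|X|+q/2$ elements. Hence $|A_w\cap X|\ge q-q/2-14J\ge q/3$.

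We now define sets $Y,R$ and numbers $b,t$ according to two cases.
\begin{itemize}
\item[-] If there are at least $|X|/3$ light vertices, let $Y$ be the set of light vertices, and put $R=X$, $b=q/3$ and $t=2J$.
\item[-] Otherwise, let $Y$ be the set of vertices of $X'$ that are not light, and put $R=\{z:\ell(z)>J\}$, $b=p/5$ and $t=4q$.
\end{itemize}
In both cases $|Y|\ge|X|/3$. Each $A_w$ with $w\in Y$ satisfies condition (i) of Lemma~\ref{lem:overlap} and has at least $b$ vertices in $R$. Using \eqref{eq:P} and \eqref{eq:load} in the second case, we also have
\begin{equation}\label{eq:R}
|R|\le900\,b|Y|/q\qquad\text{and}\qquad b\ge p^{0.1}t/10.
\end{equation}

\smallskip\noindent\textbf{Step 3: Sparsifying the family.}
By Lemma~\ref{lem:sat}(d) and minimality, any two of the sets $A_w$ are equal or share fewer than $20q$ vertices. Since $H$ has no $K_{40j,40j}$, each set occurs for fewer than $40j$ indices. Each vertex lies in $A_w$ for at most $3q$ indices.

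Put $L=\log^2p$, and select each $w\in Y$ independently with probability $L/q$. Then discard every selected $w$ for which another selected index has the same set, or some vertex of $A_w$ lies in more than $6L$ other selected sets. Given that $w$ is selected, it is discarded with probability at most $40jL/q+pe^{-L}<1/2$. So there is a family $\mathcal A$ of at least $L|Y|/(2q)$ distinct sets $A_w$, with $w\in Y$, that covers each vertex at most $7L$ times.

Repeatedly delete from $\mathcal A$ a member having at least $b/2$ vertices of $R$ that lie in no other current member. This happens at most $2|R|/b$ times, and by \eqref{eq:R} we have $2|R|/b\le3600|\mathcal A|/L<|\mathcal A|$. We are left with a nonempty family in which each member has more than $b/2$ vertices that lie in other members. Since $b/2>510t(7L)^2$, this contradicts Lemma~\ref{lem:overlap}.
\end{proof}

\begin{lemma}\label{lem:large}
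The graph $H$ has a biclique with both sides of size at least $p/2-20j$.
\end{lemma}

\begin{proof}
Let $(U,T)$ be a biclique with $|U|,|T|\ge30j$. We claim that there is a biclique $(U',T')$ with $|U'|\ge p/2-12j$ and $|T'|\ge|T|-5j$. The lemma follows by applying this to the biclique of Lemma~\ref{lem:small}, and then once more with the sides exchanged.

Take $u\in U$ and $v\in T$, and put $H_0=H-uv$. By Lemma~\ref{lem:sat}(c), $H_0\dbl{\{u\}}$ is dead. Let $Q\subseteq N_{H_0}(u)$ be maximal with $H_0\dbl Q$ live. Lemma~\ref{lem:double}, with $P=\emptyset$ and $t=j$, gives $|Q|<5j$. Put $T'=T\setminus(Q\cup\{v\})$. In $H_0\dbl Q$, the neighbourhood of each vertex of $T'$ is saturated and contains $U$. By repeated use of Lemma~\ref{lem:sat}(d) with $t=6j$, the intersection of these neighbourhoods is saturated. It therefore has at least $p/2-6j-1$ vertices. Removing the copies from it gives $U'$.
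\end{proof}

\begin{lemma}\label{lem:exact}
The graph $H$ has a biclique with $p$ vertices.
\end{lemma}

\begin{proof}
Let $(A_0,B_0)$ be the biclique from Lemma~\ref{lem:large}. Let $A$ be the set of vertices adjacent to all but at most $3j$ vertices of $B_0$, and define $B$ in the same way from $A_0$. The degree bound shows that $A\cap B=\emptyset$ and $|A|,|B|\le0.55p$.

We first show that every neighbour $v$ of a vertex $u\in A$ lies in $B$. Suppose not, and choose a set $W\subseteq A_0\setminus\{v\}$ of $3j$ non-neighbours of $v$. Note that $u\notin W$. In $H-uv$, the set $Z=N(u)$ is saturated, and $|Z\setminus B_0|\le24j$. Add edges with one end in $W$ and the other in $Z\setminus B_0$ for as long as this can be done with the graph remaining live. The resulting graph $F$ is tame. The neighbourhoods of $u$, of $v$ and of the vertices of $B_0$ have not changed.

Suppose that some $w\in W$ is adjacent in $F$ to all of $Z\setminus\{w\}$. Join $u$, one edge at a time, to the vertices of $N_F(w)\setminus(Z\cup\{u\})$. There are $O(j)$ of them and none is $v$, so the graph stays tame because $u$ is tied only to $v$. Now $u$ and $w$ are twins, so $v$ is tied to both, which is impossible.

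Hence, by the maximality of $F$, each $w\in W$ is tied to a vertex of $Z$. These $3j$ vertices of $Z$ are distinct. By Lemma~\ref{lem:sat}(b), a minimal saturated subset of $Z$ in $F$ has at most $p/2-2j$ vertices. It also has at least $0.4p-1$ vertices, so it contains a vertex of $B_0$, whose degree is at most $p/2+j$. This contradicts Lemma~\ref{lem:sat}(a).

By symmetry, every edge of $H$ that meets $A\cup B$ joins $A$ to $B$. Fix such an edge $uv$, with $u\in A$. Extend $H-uv$ to a maximal live graph $F$ by adding edges between $A$ and $B$. The pairs in $A\times B$ that are not edges of $F$ are tied, so they form a matching $M$, and $uv\in M$. By Lemma~\ref{lem:sat}(c), $B$ contains a saturated set. A minimal one avoids the vertices of $M$, and so its vertices have degree $|A|$. Lemma~\ref{lem:sat}(a) now gives
\[|A|+|B|-|M|\ge p-1.\]

The non-edges of $H$ between $A$ and $B$ contain no matching of size $|M|$, since otherwise $H$ would be isomorphic to a subgraph of the live graph $F$. By K\H{o}nig's theorem, they are covered by $|M|-1$ vertices. Deleting these vertices from $A\cup B$ leaves a biclique with at least $p$ vertices.
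\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
If $G$ were dead, then a minimal dead subgraph would have a biclique with $p$ vertices, by Lemma~\ref{lem:exact}. So $G$ is live, and Lemma~\ref{lem:colour} applies.
\end{proof}

\section{Proofs: Removing Independent Transversals}\label{sec:remove}

Let $G$, $\mathcal V=(V_1,\dots,V_m)$, $k=2\Delta$ and $r$ be as in Theorem~\ref{thm:remove}. We first describe the large bicliques of $G$. We then prove two connectivity estimates and combine them.

\subsection{Cores and slots}
Put $\varepsilon=10^{-3}$, and call a biclique \emph{large} if both sides have size at least $(1-\varepsilon)\Delta$. Fix a maximal family of vertex-disjoint large bicliques. For a member $(A_0,B_0)$, let $A$ be the set of vertices with at least $(1-2\varepsilon)\Delta$ neighbours in $B_0$, and define $B$ in the same way from $A_0$. We call $(A,B)$ a \emph{cluster}. By the degree bound, the sides of all clusters are pairwise disjoint and have size at most $(1+3\varepsilon)\Delta$.

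Every large biclique $(A',B')$ lies in a cluster. Indeed, it meets a member of the family, say $A'\cap A_0\ne\emptyset$. Then $|B'\cap B_0|\ge(1-2\varepsilon)\Delta$, and in turn $|A'\cap A_0|\ge(1-2\varepsilon)\Delta$. Hence $A'\subseteq A$ and $B'\subseteq B$.

In each cluster, fix a maximal matching of non-edges between $A$ and $B$. Its vertices are called \emph{matched}, and the two ends of a pair are \emph{partners}. Its size $\nu$ is at most $8\varepsilon\Delta$, because every pair has an end outside $A_0\cup B_0$. The unmatched vertices of the cluster form a biclique $C$, called its \emph{core}. Every vertex of the cluster has at least $0.99\Delta$ neighbours in the opposite side of $C$, and every large biclique meets a core. Put
\[\sigma=\sigma_C=k-|C|-\nu\qquad\text{and}\qquad\rho_C=\max\{r-\sigma,0\}.\]

For $v\in C$, let $d^+(v)$ be the number of neighbours of $v$ that are not in the opposite side of $C$. Both sides of $C$ have size at most $\Delta$, so
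\begin{equation}\label{eq:ext}
d^+(v)\le\min\{0.01\Delta,\ \sigma+\nu\}\qquad\text{and}\qquad\sum_{v\in C}d^+(v)\le(\sigma+\nu)\Delta.
\end{equation}
Each of the $2\nu$ matched vertices contributes at least $0.99\Delta$ to this sum. Hence $0\le\nu\le2\sigma$ and $|C|\ge k-3\sigma$.

A biclique with more than $k-r$ vertices is large, and it contains at most one end of each matched pair of its cluster. Since $|C|-\rho_C+\nu\le k-r$, \emph{it suffices to find $r$ disjoint ITs that together contain at least $\rho_C$ vertices of each core $C$}.

A \emph{slot} is a pair $(v,c)\in V(G)\times[r]$, and we write $\widehat C=C\times[r]$. Define a graph $\Gamma$ on the slots as follows. A \emph{horizontal} edge joins $(u,c)$ and $(v,c)$ whenever $uv\in E(G)$. A \emph{vertical} edge joins distinct slots $(u,c)$ and $(v,c')$ whenever $u=v$ or $u,v$ are partners. Each slot has fewer than $2r$ vertical neighbours. An independent set of $\Gamma$ is a proper partial $r$-colouring of $G$ that colours at most one end of each matched pair. From now on, $\mathcal I(W)$ and $\eta(W)$ refer to $\Gamma$.

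\subsection{The complex of partial colourings}
We call an application of Lemma~\ref{lem:filter}(b) a \emph{move at $x$}. We choose $x$ and the order of its neighbours, always listing vertical neighbours first. For the \emph{outcome} $y=y_i$, the slots of $\{y_1,\dots,y_{i-1}\}\cup N[y_i]$ are \emph{removed} and the others \emph{survive}.

\begin{lemma}\label{lem:nocore}
If $W$ contains no slot of a core, then $\eta(W)\ge|W|/k$.
\end{lemma}

\begin{proof}
The \emph{loss} $\ell_W(x)$ of $x\in W$ is $\Delta$ minus its number of horizontal neighbours in $W$. Put
\[\Psi(W)=\sum_{x\in W}\Bigl(1+\frac{\ell_W(x)}{4\Delta}\Bigr).\]
We prove the stronger bound $k\eta(W)\ge\Psi(W)$. Let $W$ be a minimal counterexample.

For a move at $x$ with outcome $y$, let $Q$ be the set of removed slots that are horizontal neighbours of $x$ or $y$. At most $4r$ other slots are removed. Let $U\subseteq W$ be nonempty, and move in $U$ at a slot of maximum loss $\ell$. Then $|Q|\le k-\ell$, so $\Psi$ drops by at most $(k-\ell)(1+\ell/(4\Delta))+5r\le k-\ell/2+5r$. By minimality,
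\begin{equation}\label{eq:bonus}
k\eta(U)\ge\Psi(U)+\tfrac12\max_{x\in U}\ell_U(x)-5r.
\end{equation}
Taking $U=W$ shows that all losses in $W$ are less than $10r$. In particular, $W$ contains no slot of a matched vertex, so no vertical edge in $W$ joins two slots of the same colour.

Every move in $W$ has a \emph{bad} outcome, meaning one whose set $W'$ of survivors satisfies $k+k\eta(W')<\Psi(W)$. Let $e$ be the number of horizontal edges between $Q$ and $W'$. Then
\[\Psi(W)-\Psi(W')\le|Q|+10r-e/(4\Delta)\qquad\text{and}\qquad|Q|\le k.\]
Combining this with minimality and with \eqref{eq:bonus} for $W'$, we see that a bad outcome satisfies
\begin{equation}\label{eq:bad}
|Q|>k-10r,\qquad e<40r\Delta,\qquad\ell_{W'}(z)<30r\text{ for all }z\in W'.
\end{equation}
By the first inequality, $y$ is one of the last $10r$ horizontal neighbours of $x$, and $x,y$ have fewer than $10r$ common horizontal neighbours. In particular, all slots of $Q$ have the same colour.

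Fix one bad outcome and its set $Q$. For the rest of the proof, neighbours are horizontal neighbours in $W$. Let $Q^\circ$ consist of the slots of $Q$ with at least $0.9\Delta$ neighbours in $Q$. Each other slot of $Q$ has at least $0.08\Delta$ surviving neighbours, so $|Q\setminus Q^\circ|\le500r$.

We claim that any nonadjacent $a,b\in Q^\circ$ have at least $0.8\Delta$ common neighbours. Otherwise, $a$ has at least $10r$ neighbours in $Q^\circ$ that are not adjacent to $b$. Move in $W$ at $a$, listing these last. A bad outcome is one of them, so $b$ survives. The set $Q'$ of this outcome has more than $k-10r$ slots, of which at most $0.2\Delta$ lie outside $Q$. Thus $|Q\setminus Q'|\le0.2\Delta+10r$, and $b$ loses at least $0.6\Delta$ neighbours. This contradicts \eqref{eq:bad} and proves the claim.

Now move in $W$ at some $x\in Q^\circ$, listing its neighbours in $Q^\circ$ last. A bad outcome gives $y\in Q^\circ$ that shares fewer than $10r$ neighbours with $x$. The sets $Q^\circ\setminus N(x)$ and $Q^\circ\setminus N(y)$ both have size at least $\Delta-510r$. Take $a$ in the first and $b$ in the second. By the claim, $a$ has at most $0.2\Delta$ neighbours outside $N(x)$, and $b$ has at most $0.2\Delta$ neighbours outside $N(y)$. So $a$ and $b$ share at most $0.4\Delta+10r$ neighbours. Hence they are distinct and, by the claim, adjacent. We have found a large biclique that meets no core, a contradiction.
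\end{proof}

\begin{lemma}\label{lem:A}
Every set $W$ of slots satisfies $\eta(W)\ge|W|/k$.
\end{lemma}

\begin{proof}
We make moves until no slot of a core remains. By Lemmas~\ref{lem:filter}(b) and~\ref{lem:nocore}, it suffices to show that, whatever the outcomes, these moves remove at most $k$ slots each on average.

A \emph{row} is the set of remaining slots in $C\times\{c\}$, for a core $C$ and a colour $c$. It is \emph{big} if it has at least $0.9k$ slots. If some nonempty row is not big, we move at a slot $x$ of such a row. Otherwise we move at a slot $x$ of a big row. We list last the neighbours of $x$ in the opposite side of its row. The move is \emph{full} if the row is big and the outcome lies in that opposite side. All other moves are \emph{cheap}.

If the outcome is not in the opposite side of the row, then by \eqref{eq:ext} at most $1.01\Delta+3r$ slots are removed. If it is in the opposite side, then at most $0.02\Delta+2r$ slots outside the row are removed. So a cheap move removes at most $0.92k$ slots.

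Consider a full move at $(v,c)$ with outcome $(w,c)$, in the core $C$. Charge to it the set $(N_G(v)\cup N_G(w))\times\{c\}$. This set has at most $k$ slots and contains all of $C\times\{c\}$. The only other slots that the move removes have the form $(v,c')$ or $(w,c')$ with $c'\ne c$. We call these \emph{strays}. Afterwards the row has at most $\Delta$ slots. So each row has at most one full move, and each row loses at most $2r$ strays.

The strays of a row that has its own full move have already been charged. Consider any other row that loses a stray, and the last full move made while this row is nonempty. The row is big before that move and loses at most $0.02\Delta+2$ slots to it. So at least $k/2$ of its slots are later removed by cheap moves. The number of uncharged strays is therefore at most $4r/k$ times the number of slots removed by cheap moves. Since $0.92k(1+4r/k)\le k$, the lemma follows.
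\end{proof}

\subsection{Colourings with quotas}
The next lemma shows that the quotas $\rho_C$ can be filled in a highly connected way, however the rest of the graph has been coloured.

\begin{lemma}\label{lem:B}
Let $W$ be a set of slots, let $F_0\in\mathcal I(W)$, and let $\mathcal C$ be a set of cores $C$ with $F_0\cap\widehat C=\emptyset$. Let $\mathcal L$ be the complex of all $F\subseteq W\cap\bigcup_{C\in\mathcal C}\widehat C$ such that $F_0\cup F$ is independent and $|F\cap\widehat C|\le\rho_C$ for each $C\in\mathcal C$. Then
\[\eta(\mathcal L)\ge\sum_{C\in\mathcal C}\tau_C,\qquad\text{where }\tau_C=\rho_C-|\widehat C\setminus W|/k.\]
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:filter}(a) three times. In each round we choose a set of slots to keep. An arbitrary face on the other slots is then \emph{fixed}, and we pass to its link, restricted to the kept slots. We show that the final complex is a matroid in which, for each $C$, the rank of the remaining slots of $\widehat C$ plus the number of fixed slots in $\widehat C$ is at least $\tau_C$. This matroid will be a direct sum over the cores, so the lemma will follow.

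For a vertex $v$ in a core of $\mathcal C$, let $L(v)$ be the set of colours $c$ such that $(v,c)$ lies in $W$ and has no neighbour in $F_0$ or among the fixed slots.

\smallskip\noindent\textbf{Round 1: One side of each core.}
Let $e(v)$ be the number of neighbours of $v$ that lie in cores of $\mathcal C$ but not in the opposite side of the core of $v$. Suppose that $\tau_C>0$, so that $\rho_C=r-\sigma$. At least $\nu$ matched vertices of the cluster of $C$ have no slot in $F_0$. Each contributes at least $0.99\Delta$ to the sum in \eqref{eq:ext}, but affects neither $L(v)$ nor $e(v)$. Any other neighbour counted by $d^+(v)$ lowers $|L(v)|-e(v)$ by at most one. Using $|C|\ge k-3\sigma$ and $\nu\le2\sigma$, we obtain
\[\sum_{v\in C}\bigl(|L(v)|-e(v)\bigr)\ge r|C|-|\widehat C\setminus W|-(\sigma+0.01\nu)\Delta\ge k\tau_C+0.9\sigma\Delta.\]
Let $D_C$ be a side of $C$ on which this sum is at least $(\tau_C+0.45\sigma)\Delta$. If $\tau_C\le0$, put $D_C=\emptyset$. Keep the slots of the vertices in $D=\bigcup_CD_C$.

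Suppose that $f_C$ slots of $\widehat C$ are now fixed. For $v\in D$, put $s(v)=|L(v)|-|N_G(v)\cap D|$, using the updated list. This is at least the old value of $|L(v)|-e(v)$ minus $f_C$. Put $n_C=\lceil\tau_C\rceil-f_C$. Only cores with $n_C\ge1$ need further attention, and they satisfy
\[\sum_{v\in D_C}s(v)>(n_C-1+0.45\sigma)\Delta.\]
In such a core, call $v\in D_C$ \emph{good} if $s(v)>\sigma/5$. Since $s(v)\le r$ and $|D_C|\le\Delta$, there are more than $(n_C-1+\sigma/4)\Delta/r$ good vertices.

\smallskip\noindent\textbf{Round 2: A sparse set of vertices.}
Call a core, and its vertices, \emph{low} if $\sigma\le k^{0.4}$. We select $n_C$ good vertices from each core with $n_C\ge1$ so that:
\begin{enumerate}[(i)]
\item no two selected low vertices are adjacent;
\item each selected vertex has at most $k^{0.15}$ selected neighbours.
\end{enumerate}
By \eqref{eq:ext}, a vertex of $D_C$ has at most $3\sigma\le3k^{0.53}$ neighbours in $D$. So if $\sigma=0$, we may select any $n_C$ good vertices. Every other core under consideration has at least $n_Ck^{0.47}/8$ good vertices. Sample these independently with probability $k^{-0.4}$. We require that each such core has at least $3n_Ck^{0.01}$ sampled vertices, that each good vertex has at most $k^{0.15}$ sampled neighbours, and that each good low vertex has at most $k^{0.01}$ sampled neighbours.

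By the Chernoff bound, each requirement fails with probability at most $\exp(-k^{0.01})$. Each shares variables with at most $k^3$ others, so the Local Lemma gives a sample satisfying them all. In each sampled low core, split the sample into $n_C$ groups of size at least $2k^{0.01}$. Theorem~\ref{thm:haxell} gives an IT of all these groups, and we select its vertices. In each remaining core, select any $n_C$ sampled vertices. Then (i) and (ii) hold. Keep the slots of the selected vertices.

\smallskip\noindent\textbf{Round 3: Disjoint lists.}
Let $v$ be a selected vertex with $e'(v)$ selected neighbours. After Round 2, we have $|L(v)|\ge s(v)+e'(v)>\sigma/5+e'(v)$. Choose sublists $L'(v)\subseteq L(v)$ of size $e'(v)+1$ so that adjacent vertices receive disjoint sublists. To do this, treat the low vertices first, which is possible by (i). The others can be treated greedily, by (ii) and the inequality $k^{0.4}/5\ge(k^{0.15}+1)^2$. Keep the slots $(v,c)$ with $c\in L'(v)$.

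After this round, each selected vertex either has a fixed slot, or still has a kept slot with no neighbour that is fixed or lies in $F_0$. No horizontal edge joins two kept slots. So the only conditions on a face of the final complex are that it has at most one slot at each vertex and respects what is left of each quota. This is a direct sum of matroids, one for each core. If $n_C\ge1$, then the rank for $C$ plus the number of fixed slots in $\widehat C$ is at least $\min\{\rho_C,f_C+n_C\}\ge\tau_C$. For the other cores we already have $f_C\ge\tau_C$.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:remove}]
Define the \emph{surplus} of a set $F$ of slots by
\[\operatorname{sp}(F)=|F|-\sum_C\min\{|F\cap\widehat C|,\rho_C\},\]
and put $\theta=mr-\sum_C\rho_C$. Since $|C|\ge k-3\sigma$, we have $\rho_C\le r|C|/k$, and so $\theta\ge0$. The surplus is monotone, so the independent sets of $\Gamma$ with surplus at most $\theta$ form a complex $\mathcal K$. We claim that
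\begin{equation}\label{eq:K}
\eta(\mathcal K[W])\ge|W|/k\quad\text{for every set $W$ of slots.}
\end{equation}

Grade all augmented chain complexes by the size of a face, and filter the relative chain complex of $(\mathcal I(W),\mathcal K[W])$ by surplus. For a face $F$, call a core $C$ \emph{overfull} if $|F\cap\widehat C|>\rho_C$. Let $F_0$ consist of the slots of $F$ that lie in overfull cores or in no core. Deleting a slot of $F_0$ from $F$ lowers the surplus. Deleting any other slot changes neither the surplus nor $F_0$.

Each quotient of the filtration is therefore a direct sum, over the possible sets $F_0$, of the chain complexes of the complexes $\mathcal L$ in Lemma~\ref{lem:B}, shifted by $|F_0|$. Here $\mathcal C$ is the set of cores that are not overfull, and $|F_0|\ge\theta+1+\sum_{C\notin\mathcal C}\rho_C$. There are $kmr$ slots in all, so Lemma~\ref{lem:B} gives
\[|F_0|+\eta(\mathcal L)\ge\theta+1+\sum_C\rho_C-\frac{kmr-|W|}{k}=1+\frac{|W|}{k}.\]
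Thus the relative homology vanishes in degrees below $1+|W|/k$. By Lemma~\ref{lem:A}, the homology of $\mathcal I(W)$ vanishes in degrees below $|W|/k$. The long exact sequence of the pair now gives \eqref{eq:K}.

The $mr$ sets $V_i\times\{c\}$ have size $k$ and partition the slots. By \eqref{eq:K} and Theorem~\ref{thm:hall}, some $F\in\mathcal K$ meets each of them exactly once. The colour classes of $F$ are $r$ disjoint ITs. Finally, $|F|=mr$ and $\operatorname{sp}(F)\le\theta$ force $|F\cap\widehat C|\ge\rho_C$ for every core $C$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=2\Delta$ be large, and let $V(G)$, after adding isolated vertices, be partitioned into classes of size $k$. By Theorem~\ref{thm:bhp}, there is a prime $p\le k+1$ such that $r=k+1-p$ is at most $k^{0.53}$. If $r\ge1$, delete the $r$ ITs given by Theorem~\ref{thm:remove}. If $r=0$, delete nothing.

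In either case, the remaining graph has classes of size $p-1$ and has no biclique with $p$ vertices. Its maximum degree is at most $\Delta=(p-1+r)/2\le p/2+p^{0.6}$. By Theorem~\ref{thm:prime}, it splits into $p-1$ ITs. Together with the deleted ones, these are $k$ disjoint ITs of $G$.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:open}

\subsection{Conclusion}
Theorem~\ref{thm:main} and the examples of Szab\'o and Tardos show that, for every sufficiently large $\Delta$, the largest strong chromatic number of a graph of maximum degree $\Delta$ is exactly $2\Delta$. We have not computed $\Delta_0$, and the value given by our argument is very large. The proof does not settle Conjecture~\ref{conj} for all smaller degrees.

\subsection{Open Problems}
The proof uses linear algebra and homology in spaces of exponential dimension, and it gives no efficient algorithm. In view of the algorithms in~\cite{GH,HH}, we ask the following.

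\begin{problem}
For fixed large $\Delta$ and classes of size $2\Delta$, can a decomposition into ITs be found in polynomial time?
\end{problem}

The exponent $0.6$ in Theorem~\ref{thm:prime} was chosen only to exceed the exponent in Theorem~\ref{thm:bhp}. We do not know how far the degree condition can be relaxed, or whether primality is needed.

\begin{problem}
Is there $c>0$ such that, for all large $k$, every graph with maximum degree at most $(1/2+c)k$ and no biclique on $k+1$ vertices is strongly $k$-colourable?
\end{problem}

\end{document}
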